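\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\ez}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Sharp stability for the Hessian Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $2\le k<n/2$, we show that the deficit in Wang's Sobolev inequality for the $k$-Hessian operator is comparable to the energy distance from the extremal functions. In particular, it controls a weighted $L^2$ distance between the gradients with exponent $2$, and the critical Lebesgue distance with exponent $k+1$. Both exponents are optimal. We also obtain the sharp one-bubble estimate for almost solutions of the Euler--Lagrange equation.
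\end{abstract}

\maketitle

\section{Introduction}

Once the optimal constant in an inequality is known, one would like to know how close to an extremal a function must be if it almost attains that constant. For Sobolev inequalities with a semilinear or quasilinear Euler--Lagrange equation this is by now well understood, see for instance \cite{BE,CFMP,FN,N,FZ,DEFFL,ZZ}. Here we answer the question for the Sobolev inequality of the $k$-Hessian operator, whose Euler--Lagrange equation is fully nonlinear.

\subsection{The Hessian Sobolev inequality}
Let $k$ be an integer with $2\le k<n/2$. For a symmetric $n\times n$ matrix $M$, let $\sigma_j(M)$ be the $j$-th elementary symmetric function of its eigenvalues, and set
$$\Gamma_k:=\{M:\ \sigma_j(M)>0\ \text{ for }1\le j\le k\}.$$
A $C^2$ function $u$ is {\it admissible} if $D^2u\in\overline\Gamma_k$ everywhere, and we write $\sigma_k[u]:=\sigma_k(D^2u)$. Let $\cK$ be the set of admissible functions on $\R^n$ that tend to zero at infinity. These functions are subharmonic, so they are either negative or identically zero. The Hessian energy and the energy class are
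$$E(u):=\int_{\R^n}(-u)\,\sigma_k[u]\,dx,\qquad \cE:=\{u\in\cK:\ E(u)<\infty\}.$$
The Hessian Sobolev inequality of Wang \cite{W} (see \cite{V} for this formulation on the whole space) states that
\begin{equation}\label{HS}
E(u)\ge S\|u\|_{q}^{k+1}\qquad\forall\,u\in\cE,\qquad q:=\frac{n(k+1)}{n-2k},
\end{equation}
where $S=S(n,k)>0$ denotes the optimal constant. It is the basis of the variational theory of Hessian equations \cite{CW}, and for $k=1$ it reduces to the Sobolev inequality in $\dot W^{1,2}(\R^n)$.

Wang also found that the optimal constant is attained by
$$V(x):=-\alpha\,(1+|x|^2)^{-\beta/2},\qquad \beta:=\frac{n-2k}{k}.$$
We fix $\alpha>0$ by $\alpha^{q-k-1}=\binom nk\beta^k$, so that $V$ solves
\begin{equation}\label{EL}
\sigma_k[u]=|u|^{q-1}.
\end{equation}
The maps $u\mapsto b^{n/q}u(b(\cdot-x_0))$, with $b>0$ and $x_0\in\R^n$, preserve \eqref{EL} and both sides of \eqref{HS}. We call them {\it symmetries}. We denote by $\cM_1$ the orbit of $V$ under the symmetries, and we set $\cM:=\{tv:\ t>0,\ v\in\cM_1\}$.

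\subsection{The stability question: the Brezis--Lieb problem for Hessian operators}
The {\it deficit} of $u\in\cE$ is
$$\delta(u):=E(u)-S\|u\|_q^{k+1}.$$
For $k=1$, Brezis and Lieb \cite{BL85} asked whether the deficit bounds a distance to the extremals, and Bianchi and Egnell \cite{BE} proved that it is comparable to $\inf_{v}\|Du-Dv\|_2^2$.

Leaving the Hilbertian setting took a long time. For the Sobolev inequality in $\dot W^{1,p}$, estimates with non-optimal exponents were obtained in \cite{CFMP,FN,N}. Figalli and Zhang \cite{FZ} then proved gradient stability with the sharp exponent $\max\{2,p\}$. Sharp results have since been obtained for the trace inequality \cite{MZZ} and for the affine Sobolev inequality \cite{FLZ,FLY}. For almost solutions of the Euler--Lagrange equation near one bubble, the sharp estimate is due to Ciraolo, Figalli, and Maggi \cite{CFM} when $p=2$, and to Liu and Zhang \cite{LZ} for general $p$.

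Among fully nonlinear problems, the closest results are those of Frank and Peteranderl \cite{FP} and of Peteranderl \cite{P} on the $\sigma_2$- and $\sigma_k$-curvature inequalities. Those inequalities involve the Schouten tensor of a conformal metric and are conformally invariant, which \eqref{HS} is not. To our knowledge, no stability estimate for \eqref{HS} was known for $k\ge2$, with any distance or exponent.

Since $\cE$ is a cone and not a normed space, we first need a substitute for $\|Du-Dv\|_2^2$. We use the analogue of Aubin's functional in K\"ahler geometry \cite{A},
\begin{equation}\label{defI}
I(u,v):=\int_{\R^n}(v-u)\bigl(\sigma_k[u]-\sigma_k[v]\bigr)\,dx.
\end{equation}
This nonnegative quantity compares $u$ and $v$ at the level of the gradients: by Lemma~\ref{expansion},
$$I(u,v)=\int_{\R^n}\int_0^1D\sigma_k\bigl(tD^2u+(1-t)D^2v\bigr)\,D(u-v)\cdot D(u-v)\,dt\,dx.$$

Our main result is the following.

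\begin{thm}\label{main}
Let $2\le k<n/2$. There exists $c=c(n,k)>0$ such that, for every $u\in\cE$,
\begin{equation}\label{two sided}
c\inf_{v\in\cM}I(u,v)\le\delta(u)\le k\inf_{v\in\cM}I(u,v)
\end{equation}
and
\begin{equation}\label{norms}
\delta(u)\ge c\inf_{v\in\cM}\biggl\{\|u-v\|_q^{k+1}+\int_{\R^n}|D^2v|^{k-1}|Du-Dv|^2\,dx\biggr\}.
\end{equation}
\end{thm}

Because \eqref{two sided} is two-sided, the deficit cannot control any stronger distance. The same method applies to almost solutions of \eqref{EL}. In the next statement, $S^{n/2k}=\|V\|_q^q$ is the mass of one bubble.

\begin{thm}\label{critical}
Let $2\le k<n/2$. There exists $C=C(n,k)$ such that, for every $u\in\cE$ with $\frac12S^{n/2k}\le\|u\|_q^q\le\frac32S^{n/2k}$,
$$\inf_{v\in\cM_1}\Bigl\{I(u,v)+\|u-v\|_q^{k+1}\Bigr\}\le C\,\bigl\|\sigma_k[u]-|u|^{q-1}\bigr\|_{q'}^{\frac{k+1}{k}}.$$
\end{thm}

\begin{rem}
None of the exponents can be improved.

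First take $u=V+\ez\psi$ with $0\ne\psi\in C_c^\infty(\R^n)$. For small $\ez$ this function is admissible, and $\delta(u)\le kI(u,V)\le C\ez^2$. Any $v\in\cM$ close to $u$ in $L^q$ has parameters close to those of $V$. Since $\psi$ is not tangent to $\cM$, the weighted $L^2$ distance between $Du$ and $Dv$ is at least $c\ez$. So this distance cannot appear in \eqref{norms} with a power less than $2$.

Next take $u=V+\ez V_b$, where $V_b:=b^{n/q}V(b\,\cdot)$, the number $\ez$ is small, and $b\to\infty$. Since $D^2V\in L^{kq'}$, the products $|D^2V|^j|D^2V_b|^{k-j}$ tend to zero in $L^{q'}$ for $0<j<k$. Therefore
$$E(u)\to(1+\ez^{k+1})E(V),\qquad \bigl\|\sigma_k[u]-|u|^{q-1}\bigr\|_{q'}\to(\ez^k-\ez^{q-1})\|V\|_q^{q-1},$$
and in particular $\delta(u)\le C\ez^{k+1}$ for large $b$. The elements of $\cM$ that are close to $V$ in $L^q$ are uniformly bounded. Hence, integrating over $B(0,1/b)$, we get $\inf_{v\in \cM}\|u-v\|_q\ge c\ez$ for large $b$. This shows that the exponent $k+1$ in \eqref{norms} and the exponent $\frac{k+1}k$ in Theorem~\ref{critical} are optimal.
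\end{rem}

\subsection{Strategy of the proof}
The scheme of \cite{BE} is to write $u=v+w$ with $v\in\cM$, expand the deficit to second order in $w$, and use a spectral gap. This does not work for \eqref{HS}. The terms of order three and higher contain $D^2w$, which need not be small when the deficit is small, and they can be much larger than the quadratic term.

We use instead the key idea of Figalli and Zhang \cite{FZ}. They replace the second variation by a nonnegative quadratic expression whose weights depend on $u$ itself. This expression is strong enough to absorb the superquadratic part of the Lebesgue norm. They then normalize $w$ by the size of the expression, and show by compactness that the spectral gap of the linearized operator persists.

In our setting this expression is $\sum_{j=0}^{k-1}(k-j)\int A_jDw\cdot Dw$, where $A_j\ge0$ is a mixed Newton tensor of $D^2u$ and $D^2v$. Three difficulties remain.

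First, there is no pointwise inequality that extracts a Sobolev norm of $w$ from this expression, and \eqref{HS} does not apply to $w$, which is not admissible. We prove a Hardy inequality for differences of admissible functions, and deduce from it that $\|w\|_q^{k+1}\le CI(u,v)$.

Second, the weights in \cite{FZ} converge almost everywhere as $u\to v$, while the matrices $A_j$ can oscillate and concentrate. Oscillating coefficients could lower the limiting energy and destroy the gap. We rule this out by exchanging the roles of $w$ and of a test function in a symmetric multilinear form, see \eqref{exchange}.

Third, we need the compactness of extremizing sequences, and admissibility is not preserved by cut-offs or by the usual rearrangements. We work with the inverse of $\sigma_k^{1/k}$, which is a sublinear operator, much as one works with a Riesz potential. Sublinearity also gives the regularity of the limits, which can then be classified by moving planes.

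\subsection{Structure of the paper}
Section~\ref{sect:energy} contains the expansion of the energy and the inequalities for differences. The linear and nonlinear spectral gaps are proved in Section~\ref{sect:gap}, compactness in Section~\ref{sect:compact}, and the two theorems in Section~\ref{sect:proof}. In the two appendices we construct the inverse operator and classify the solutions of \eqref{EL}.

\medskip
\noindent{\bf Notation.} Integrals are over $\R^n$ unless a domain is indicated. We write $\|\cdot\|_p$ for the norm of $L^p(\R^n)$, $L^p_+$ for its nonnegative elements, and $B_R:=B(0,R)$. The constants $c,C>0$ may change from line to line. Inside a multilinear expression, $u^{(j)}$ stands for $j$ copies of $u$. We set
$$q':=\frac q{q-1},\qquad r:=kq'=\frac{n(k+1)}{n+2},\qquad a:=\frac{q-1}{k}=\frac qr,\qquad m:=S^{n/2k},$$
and we note that
$$k<r<\frac n2,\qquad \frac1r=\frac1q+\frac2n,\qquad (a-1)\frac n2=q,\qquad S\,m^{\frac{k+1}q}=m.$$

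\section{Energy inequalities for admissible functions}\label{sect:energy}

We recall some classical facts \cite{Ga,CNS,R}. The set $\Gamma_k$ is an open convex cone, its closure contains the nonnegative matrices, and $\Gamma_k=\overline\Gamma_k\cap\{\sigma_k>0\}$. The function $F:=\sigma_k^{1/k}$ is concave and $1$-homogeneous on $\overline\Gamma_k$, hence superadditive, and $DF$ is positive definite on $\Gamma_k$. We write $F[u]:=F(D^2u)$. Since $2\sigma_2(M)=(\tr M)^2-|M|^2$ and $k\ge2$, we have $|M|\le\tr M$ on $\overline\Gamma_k$.

Let $\sigma(M_1,\dots,M_k)$ be the symmetric multilinear form with $\sigma(M,\dots,M)=\sigma_k(M)$. It is nonnegative when all the $M_i$ belong to $\overline\Gamma_k$. For $C^2$ functions we define the bracket below, and the symmetric matrix field $A(u_2,\dots,u_k)$, by
$$[u_1,\dots,u_k]:=\sigma(D^2u_1,\dots,D^2u_k)=\tr\bigl(A(u_2,\dots,u_k)D^2u_1\bigr).$$
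The field $A=A(u_2,\dots,u_k)$ is continuous and divergence free in the sense of distributions. It is nonnegative if $u_2,\dots,u_k$ are admissible. Thus the operator $L:=\tr(AD^2\,\cdot\,)$ satisfies
\begin{equation}\label{parts}
\int\varphi\,L\psi=-\int A\,D\varphi\cdot D\psi
\end{equation}
whenever $\psi\in C^2$ and $\varphi\in C^1$, and one of them has compact support.

Let $\rho:=|x|$ and $y:=\rho^2/(1+\rho^2)$. The tangential eigenvalues of $D^2V$ equal $\omega:=\alpha\beta(1+\rho^2)^{-n/2k}$, and the radial one equals $\omega(1-\frac nky)$. Hence
\begin{equation}\label{sigmaV}
\sigma_j(D^2V)=\binom nj\omega^j\Bigl(1-\frac jky\Bigr).
\end{equation}
In particular $D^2V\in\Gamma_k$, the function $V$ solves \eqref{EL}, and $V\in\cE$.

\subsection{Expansion of the energy}
For $u_0,\dots,u_k\in\cK$ we define the mixed energy
$$E(u_0,\dots,u_k):=\int(-u_0)[u_1,\dots,u_k]\in[0,\infty].$$
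The next lemma collects properties that are familiar from pluripotential theory; compare \cite{Ce}, and \cite{V} for \eqref{H1}. We give the proof because we assume no rate of decay at infinity.

\begin{lem}\label{mixed}
The class $\cE$ is a convex cone, and the mixed energy extends to a finite symmetric multilinear form on the vector space $\cE-\cE$. On this space
\begin{equation}\label{dirichlet}
E(u_0,\dots,u_k)=\int A(u_2,\dots,u_k)\,Du_0\cdot Du_1.
\end{equation}
Moreover, for $u,v\in\cE$,
\begin{align}
\int|u|\,\sigma_k[v]&\le E(u)^{\frac1{k+1}}E(v)^{\frac k{k+1}},\label{H1}\\
\Bigl(\int|u|\,\sigma_k[v]\Bigr)^k&\le E(v)^{k-1}\int|v|\,\sigma_k[u].\label{H2}
\end{align}
\end{lem}

\begin{proof}
$\bullet$ {\it Step 1: symmetry.} Let $u_0,\dots,u_k\in\cK\setminus\{0\}$, and let $A$ and $L$ correspond to $u_2,\dots,u_k$. Fix a smooth convex nondecreasing function $\chi$ that is constant for $t\le-2$ and equals $t$ for $t\ge-1$. The functions $\varphi_\ez:=\ez\chi(u_0/\ez)-u_0$ are nonnegative, have compact support, and increase to $-u_0$ as $\ez\downarrow0$. Also $L\varphi_\ez\ge-Lu_0$. Hence, by \eqref{parts},
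$$\int\varphi_\ez\,Lu_1=\int u_1\,L\varphi_\ez\le\int(-u_1)Lu_0.$$
Letting $\ez\to0$ and exchanging $u_0$ and $u_1$, we see that the mixed energy is symmetric on $\cK$. Consequently, it does not decrease when one of its arguments is replaced by a smaller element of $\cK$.

We also have
$$\int\varphi_\ez\,Lu_1=\int\bigl(1-\chi'(u_0/\ez)\bigr)A\,Du_0\cdot Du_1.$$
By monotone convergence, \eqref{dirichlet} holds if $u_0=u_1$. By dominated convergence, it then holds whenever $E(u_i,u_i,u_2,\dots,u_k)<\infty$ for $i=0,1$.

\smallskip
\noindent$\bullet$ {\it Step 2: finiteness.} Let $u,v\in\cE\setminus\{0\}$ and $e_j:=E(u^{(j)},v^{(k+1-j)})$. If all the $e_j$ are finite, then \eqref{dirichlet} and the Cauchy--Schwarz inequality give
\begin{equation}\label{logconvex}
e_j^2\le e_{j-1}e_{j+1}\qquad\text{for }1\le j\le k,
\end{equation}
and therefore $e_j\le\max\{E(u),E(v)\}$.

In general, let $u_N:=\bigl(\frac1u+\frac1{NV}\bigr)^{-1}$ and define $v_N$ in the same way. The function $(s,t)\mapsto(\frac1s+\frac1t)^{-1}$ is convex and increasing in each variable on $(-\infty,0)^2$, so $u_N\in\cK$. Moreover $u_N\ge\max\{u,NV\}$, and $u_N\to u$ in $C^2_{\rm loc}$ as $N\to\infty$. By Step 1, the mixed energies of $u_N$ and $v_N$ are at most $N^{k+1}E(V)$. Being finite, they are at most $\max\{E(u_N),E(v_N)\}\le\max\{E(u),E(v)\}$. By Fatou's lemma all the $e_j$ are finite.

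Thus $u+v\in\cE$, and $E(u_0,\dots,u_k)\le E(u_0+\dots+u_k)<\infty$ on $\cE$. Multilinearity extends the form, together with \eqref{dirichlet}, to $\cE-\cE$. Finally, \eqref{logconvex} gives $e_1\le e_0^{1-1/j}e_j^{1/j}$. The choices $j=k+1$ and $j=k$ yield \eqref{H1} and \eqref{H2}.
\end{proof}

Given $u,v\in\cE$, we write $w:=u-v$ and, for $0\le j\le k-1$,
$$A_j:=A(u^{(j)},v^{(k-1-j)}),\qquad I_j(u,v):=\int A_j\,Dw\cdot Dw\ge0.$$
We also set $J(u,v):=\sum_{j=0}^{k-1}(k-j)I_j(u,v)$. The following identity takes the place of the vector inequalities in \cite[Lemma 2.1]{FZ}.

\begin{lem}\label{expansion}
For $u,v\in\cE$ we have $I=\sum_{j=0}^{k-1}I_j$, hence $I\le J\le kI$. Moreover,
\begin{equation}\label{exp}
E(u)=E(v)-(k+1)\int w\,\sigma_k[v]+J(u,v).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{dirichlet}, $I_j=E(w,w,u^{(j)},v^{(k-1-j)})=e_{j+2}-2e_{j+1}+e_j$, with $e_j$ as in the previous proof. Summing, we find
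$$\sum_jI_j=(e_{k+1}-e_k)-(e_1-e_0)=I,\qquad J=e_{k+1}-e_0-(k+1)(e_1-e_0).$$
Since $e_1-e_0=-\int w\,\sigma_k[v]$, this proves \eqref{exp}.
\end{proof}

\subsection{Hardy and Sobolev inequalities for differences}
In the next proof we trade one factor $D^2\phi$ at a time for a power of $w$. This is modeled on an argument of B\l ocki \cite{Bl} for the complex Monge--Amp\`ere operator.

\begin{lem}\label{hardy}
For all $u,v\in\cE$ and $\phi\in\cK\setminus\{0\}$,
$$\int|u-v|^{k+1}\,\frac{\sigma_k[\phi]}{|\phi|^k}\le2^{k-2}k(k+1)\,I(u,v).$$
\end{lem}

\begin{proof}
Let $\eta\ge0$ be a smooth convex function that vanishes near $0$ and satisfies $|\eta'|\le1$. Set $\zeta:=\eta(w)\in C^2_c(\R^n)$, $z:=u+v$, and
$$X_j:=\int\zeta^{j+1}|\phi|^{-j}\,[\phi^{(j)},z^{(k-j)}],\qquad1\le j\le k.$$

Let $2\le j\le k$, and let $L$ correspond to $A(\phi^{(j-1)},z^{(k-j)})$. Since $Lu,Lv\ge0$, we have $L\zeta\ge\eta'(w)Lw\ge-Lz$. The function $H(s,t):=s^{j+1}(-t)^{1-j}$ is $C^2$ on $\{s\ge0,\,t<0\}$. It is convex there, because its Hessian has nonnegative diagonal entries and determinant $(j^2-1)s^{2j}t^{-2j}$. Therefore
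$$0=\int L\bigl(H(\zeta,\phi)\bigr)\ge\int\partial_sH\,L\zeta+\partial_tH\,L\phi\ge-(j+1)X_{j-1}+(j-1)X_j.$$
It follows that $X_k\le\frac{k(k+1)}2X_1$.

Now let $A:=A(z^{(k-1)})=\sum_j\binom{k-1}jA_j$. By \eqref{parts},
$$X_1=\int\Bigl(-\frac{2\zeta}{|\phi|}A\,D\zeta\cdot D\phi-\frac{\zeta^2}{\phi^2}A\,D\phi\cdot D\phi\Bigr)\le\int A\,D\zeta\cdot D\zeta\le2^{k-1}I(u,v).$$
We conclude by letting $\eta(t)\to|t|$ and using Fatou's lemma.
\end{proof}

To choose $\phi$ we need to invert $F$. Let $\cG$ be the set of smooth positive functions $g$ such that $g+|D^2g|\le K|V|^a$ for some constant $K$. It contains $g_0+\ez|V|^a$ whenever $0\le g_0\in C_c^\infty(\R^n)$ and $\ez>0$, so it is dense in $L^r_+$. The following proposition is proved in Appendix~\ref{app:G}.

\begin{prop}\label{G}
There is a Lipschitz map $G:L^r_+\to L^q_+$ with the following properties.

\noindent(i) If $u\in\cK$ and $F[u]\in L^r$, then $G(F[u])=-u$. If $g\in\cG$, then $-Gg\in\cE$ and $F[-Gg]=g$.

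\noindent(ii) $G$ commutes with translations and with multiplication by nonnegative constants, and
$$Gg_1-Gg_2\le G\bigl((g_1-g_2)_+\bigr).$$
In particular, $G$ is monotone and subadditive, and $|Gg_1-Gg_2|\le G(|g_1-g_2|)$.

\noindent(iii) If $H$ is a half-space, $u_1,u_2\in\cK$ agree on $\partial H$, and $F[u_1],F[u_2]\in L^r$, then
$$u_2-u_1\le G\bigl((F[u_1]-F[u_2])_+\mathbf 1_H\bigr)\qquad\text{a.e. in }H.$$

\noindent(iv) If $r\le s<\frac n2$ and $\frac1p=\frac1s-\frac2n$, then $\|Gg\|_p\le C(n,k,s)\|g\|_s$. Also, $\|Gg\|_\infty\le C(\|g\|_r+\|g\|_n)$.

\noindent(v) If $u\in\cK$ and $g=F[u]\in L^r$, then
$$\|u\|_q\le C\|g\|_r^{\frac rq}\,\|g\|_*^{1-\frac rq},\qquad\text{where }\ \|g\|_*:=\sup_{x\in\R^n,\,t>0}t^{\frac nr}\Bigl(t^{-n}\int_{B(x,t)}g^k\Bigr)^{\frac1k}.$$
\end{prop}

\begin{cor}\label{sobolev}
For all $u,v\in\cE$,
\begin{equation}\label{diff}
\|u-v\|_q^{k+1}\le C(n,k)\,I(u,v).
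\end{equation}
Furthermore, for all $g\in L^r_+$,
\begin{equation}\label{Gbounds}
\|Gg\|_q\le m^{-2/n}\|g\|_r,\qquad\Bigl(\int|V|^{q-1}Gg\Bigr)^k\le C\int|V|\,g^k.
\end{equation}
\end{cor}

\begin{proof}
Let $g\in\cG$ and $\phi:=-Gg$. By H\"older's inequality,
\begin{equation}\label{Ephi}
E(\phi)=\int|\phi|g^k\le\|\phi\|_q\|g\|_r^k\le C\|g\|_r^{k+1}.
\end{equation}
Hence Lemma~\ref{hardy} gives
$$\int|u-v|\,g^k\le\Bigl(\int|u-v|^{k+1}\frac{g^k}{|\phi|^k}\Bigr)^{\frac1{k+1}}E(\phi)^{\frac k{k+1}}\le C\,I(u,v)^{\frac1{k+1}}\|g^k\|_{q'},$$
and \eqref{diff} follows by duality. Combining \eqref{Ephi} with \eqref{HS}, we get $\|\phi\|_q\le S^{-1/k}\|g\|_r=m^{-2/n}\|g\|_r$. The second bound in \eqref{Gbounds} is \eqref{H2} applied to $\phi$ and $V$. Both bounds extend from $\cG$ to $L^r_+$ by continuity.
\end{proof}

\section{Spectral gaps}\label{sect:gap}

In this section $v=V$. The matrix of the linearized operator is
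$$T:=D\sigma_k(D^2V)=k\,A(V^{(k-1)}).$$
Its radial eigenvalue $T_0$ and its tangential eigenvalue $\theta T_0$ are given by
$$T_0=\binom{n-1}{k-1}\omega^{k-1},\qquad\theta=1-\frac{n(k-1)}{k(n-1)}\,y\in\Bigl[\frac{n-k}{k(n-1)},1\Bigr].$$
So $T$ is comparable to $|D^2V|^{k-1}{\rm Id}$, and also to $(1+\rho^2)^{-\gamma}{\rm Id}$ with $\gamma:=\frac{n(k-1)}{2k}$. By \eqref{sigmaV},
\begin{equation}\label{weight}
|V|^{q-2}=\frac{\sigma_k[V]}{|V|}=\frac{n\beta}k\,\frac{T_0}{(1+\rho^2)^2}.
\end{equation}

\subsection{Compact embedding}
Let $X$ be the Hilbert space of functions $\varphi\in W^{1,2}_{\rm loc}(\R^n)$ with
$$\int(1+\rho^2)^{-\gamma}|D\varphi|^2+(1+\rho^2)^{-\gamma-1}\varphi^2<\infty.$$
By cutting off and mollifying, $C_c^\infty(\R^n)$ is dense in $X$.

\begin{lem}\label{embedding}
The quantity $(\int T\,D\varphi\cdot D\varphi)^{1/2}$ is an equivalent norm on $X$. Every $C^1$ function that tends to zero at infinity, and for which this quantity is finite, belongs to $X$. The embedding of $X$ into $L^2(\R^n;|V|^{q-2})$ is compact.
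\end{lem}

\begin{proof}
Since $n-2\gamma-2=\beta$, we have ${\rm div}\bigl(x(1+\rho^2)^{-\gamma-1}\bigr)\ge\beta(1+\rho^2)^{-\gamma-1}$. We multiply by $\varphi^2$, integrate by parts, and use the Cauchy--Schwarz inequality. For compactly supported Lipschitz functions this gives
$$\int(1+\rho^2)^{-\gamma-1}\varphi^2\le\frac4{\beta^2}\int(1+\rho^2)^{-\gamma}|D\varphi|^2,$$
which proves the first claim. For the second one, apply this inequality to $(|\varphi|-\ez)_+$ and let $\ez\to0$. Finally, \eqref{weight} gives $\int_{\R^n\setminus B_R}|V|^{q-2}\varphi^2\le CR^{-2}\|\varphi\|_X^2$, so compactness follows from Rellich's theorem.
\end{proof}

\subsection{Spectral gap}
The tangent space to $\cM$ at $V$ is
$$T_V\cM={\rm span}\{V,\ x\cdot DV,\ \partial_1V,\dots,\partial_nV\}.$$
Orthogonality to $T_v\cM$ is always understood in $L^2(\R^n;|v|^{q-2})$. This space contains $L^q$, since $q>2$.

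\begin{prop}\label{linear gap}
There exists $\lambda=\lambda(n,k)>0$ such that, for every $\varphi\in X$ orthogonal to $T_V\cM$,
$$\int T\,D\varphi\cdot D\varphi\ge(q-1+2\lambda)\int|V|^{q-2}\varphi^2.$$
\end{prop}

\begin{proof}
By Lemma~\ref{embedding}, the problem $-{\rm div}(TD\varphi)=\mu|V|^{q-2}\varphi$ in $X$ has discrete spectrum. So it is enough to show that the eigenfunctions with $\mu\le q-1$ belong to $T_V\cM$. By homogeneity, $V$ is an eigenfunction with $\mu=k$. Differentiating \eqref{EL}, we see that each $\partial_iV$ is an eigenfunction with $\mu=q-1$. We decompose into spherical harmonics $Y_\ell$ of degree $\ell$.

\smallskip
\noindent$\bullet$ {\it The case $\ell=0$.} Write $\varphi=Vh(y)$. In the variable $y$, the measure $|V|^q\,dx$ is a constant multiple of
$$d\nu:=y^{\frac n2-1}(1-y)^{\frac n{2k}-1}\,dy.$$
By \eqref{weight}, $T_0V^2|Dy|^2=\frac{4k}{n\beta}\,y(1-y)|V|^q$. Hence the equation becomes
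$$-y(1-y)h''-\Bigl(\frac n2-\frac{n(k+1)}{2k}y\Bigr)h'=\frac{n\beta}{4k}(\mu-k)\,h.$$
It is solved by the Jacobi polynomial $P_j$ of degree $j$ associated with $\nu$, with
$$\mu=\mu_j:=k+\frac{4k}{n\beta}\,j\Bigl(j-1+\frac{n(k+1)}{2k}\Bigr).$$
The functions $VP_j(y)$ belong to $X$, and polynomials are dense in $L^2(\nu)$, so these are all the radial eigenfunctions. We have $\mu_0=k$, $\mu_1=q-1$, and $\mu_j>q-1$ for $j\ge2$. The first two eigenfunctions span the same space as $V$ and $x\cdot DV=-\beta yV$.

\smallskip
\noindent$\bullet$ {\it The case $\ell\ge1$.} The Rayleigh quotient of $f(\rho)Y_\ell$ is
$$\int_0^\infty T_0\Bigl(f'^2+\theta\,\frac{\ell(\ell+n-2)}{\rho^2}f^2\Bigr)\rho^{n-1}d\rho\ \Big/\int_0^\infty|V|^{q-2}f^2\rho^{n-1}d\rho.$$
If $f$ is a minimizer, then so is $|f|$, and uniqueness for the associated ODE shows that $f$ has no zeros in $(0,\infty)$. Thus the minimizing profile is unique up to a factor, and it is not orthogonal to $V'>0$. For $\ell=1$ it is therefore $V'$, and the lowest eigenvalue is $q-1$. Since the quotient is strictly increasing in $\ell$, all eigenvalues with $\ell\ge2$ are larger than $q-1$.
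\end{proof}

We now transfer the gap to the nonlinear quantities $I$ and $J$. This is the counterpart of the perturbed spectral gap in \cite[Section 3.2]{FZ}.

\begin{prop}\label{nonlinear gap}
Let $\lambda$ be as in Proposition~\ref{linear gap}. There exists $\bar\ez=\bar\ez(n,k)>0$ with the following property. If $u\in\cE$, $I(u,V)\le\bar\ez$, and $w=u-V$ is orthogonal to $T_V\cM$, then
$$\min\Bigl\{I(u,V),\,\frac2{k+1}J(u,V)\Bigr\}\ge(q-1+\lambda)\int|V|^{q-2}w^2.$$
\end{prop}

\begin{proof}
Suppose that the inequality fails along a sequence $u_i=V+w_i$, with $w_i$ orthogonal to $T_V\cM$ and $\ez_i^2:=I(u_i,V)\to0$. Then $w_i\not\equiv0$. Since
$$\int T\,Dw_i\cdot Dw_i=kI_0(u_i,V)\le k\ez_i^2,$$
we have $\ez_i>0$, and $\varphi_i:=w_i/\ez_i$ is bounded in $X$ by Lemma~\ref{embedding}. Along a subsequence, $\varphi_i\to\varphi$ weakly in $X$ and strongly in $L^2(\R^n;|V|^{q-2})$. The limit is orthogonal to $T_V\cM$. Because $J\ge I$, the failure of the inequality gives $(q-1+\lambda)\int|V|^{q-2}\varphi^2\ge\frac2{k+1}$, so $\varphi\ne0$.

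We claim that
\begin{equation}\label{lsc}
\liminf_{i\to\infty}\ \ez_i^{-2}\,k\,I_j(u_i,V)\ge\int T\,D\varphi\cdot D\varphi\qquad\text{for }0\le j\le k-1.
\end{equation}
Both $I$ and $\frac2{k+1}J$ are convex combinations of the numbers $kI_j$. Hence \eqref{lsc} implies $\int T\,D\varphi\cdot D\varphi\le(q-1+\lambda)\int|V|^{q-2}\varphi^2$, which contradicts Proposition~\ref{linear gap}.

To prove \eqref{lsc}, fix $\psi\in C_c^\infty(\R^n)$. Since $D^2V$ takes values in the open cone $\Gamma_k$, there is $K=K(\psi)$ such that $KV\pm\psi\in\cE$. In particular $\psi\in\cE-\cE$. Write $A_{i,j}:=A(u_i^{(j)},V^{(k-1-j)})$, so that $A_{i,0}=T/k$. For $j\le k-2$ let $Z_{i,j}:=A(\psi,u_i^{(j)},V^{(k-2-j)})$. The admissibility of $KV\pm\psi$ gives
$$-KA_{i,j}\le Z_{i,j}\le KA_{i,j}.$$
For any $\xi\in\cE-\cE$, the symmetry of the mixed energy allows us to exchange $\psi$ and $w_i$:
\begin{equation}\label{exchange}
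\int(A_{i,j+1}-A_{i,j})D\psi\cdot D\xi=E\bigl(\psi,\xi,w_i,u_i^{(j)},V^{(k-2-j)}\bigr)=\int Z_{i,j}\,Dw_i\cdot D\xi.
\end{equation}
By the Cauchy--Schwarz inequality and $I_j(u_i,V)\le\ez_i^2$, it follows that
$$\Bigl|\int(A_{i,j+1}-A_{i,j})D\psi\cdot D\xi\Bigr|\le K\ez_i\Bigl(\int A_{i,j}\,D\xi\cdot D\xi\Bigr)^{1/2}.$$
We use this with $\xi=\psi$, and with $\xi=\varphi_i$, for which the last integral is at most $1$. By induction on $j$ we obtain, for all $j\le k-1$,
$$k\int A_{i,j}\,D\psi\cdot D\psi\to\int T\,D\psi\cdot D\psi,\qquad k\int A_{i,j}\,D\psi\cdot D\varphi_i\to\int T\,D\psi\cdot D\varphi.$$
Since $A_{i,j}\,D(\varphi_i-\psi)\cdot D(\varphi_i-\psi)\ge0$, we conclude that
$$\liminf_{i\to\infty}\ k\int A_{i,j}\,D\varphi_i\cdot D\varphi_i\ge2\int T\,D\psi\cdot D\varphi-\int T\,D\psi\cdot D\psi.$$
Letting $\psi\to\varphi$ in $X$ proves \eqref{lsc}.
\end{proof}

\section{Compactness}\label{sect:compact}

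We need the following classification, which is proved in Appendix~\ref{app:class}.

\begin{prop}\label{classification}
If $0\ne U\in L^q_+$ satisfies $U=G(U^a)$, then $-U\in\cM_1$.
\end{prop}

The next argument adapts Lieb's method for the Hardy--Littlewood--Sobolev inequality \cite{Li} to the sublinear operator $G$.

\begin{prop}\label{PS}
Let $u_i\in\cE$ satisfy $\|\sigma_k[u_i]-|u_i|^{q-1}\|_{q'}\to0$ and $\|u_i\|_q^q\to\bar m\in(0,2m)$. Then, after passing to a subsequence and applying symmetries, $u_i\to V$ in $L^q$.
\end{prop}

\begin{proof}
Let $U_i:=-u_i$ and $g_i:=F[u_i]$. Since $|s-t|^k\le|s^k-t^k|$ for $s,t\ge0$, we have $\|g_i-U_i^a\|_r\to0$. In particular $\|g_i\|_r^r\to\bar m$, and Proposition~\ref{G}(v) gives $\|g_i\|_*\ge c>0$. After applying symmetries, we can assume that $\int_{B_1}g_i^k\ge c$. By Proposition~\ref{G}(i), $U_i=Gg_i$.

The functions $u_i$ are subharmonic and bounded in $L^q$, hence precompact in $L^1_{\rm loc}$. So, along a subsequence, $U_i\to U\in L^q_+$ and $g_i\to g:=U^a$ almost everywhere. Then $g_i^k\rightharpoonup g^k$ in $L^{q'}$, which shows that $U\ne0$.

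Let $h_i:=|g_i-g|$. Since $h_i^k\rightharpoonup0$ in $L^{q'}$, the second bound in \eqref{Gbounds} gives $Gh_i\to0$ in $L^1_{\rm loc}$. As
\begin{equation}\label{remainder}
|U_i-Gg|\le Gh_i,
\end{equation}
we deduce that $U=Gg=G(U^a)$. By Proposition~\ref{classification}, $-U\in\cM_1$.

Note that the inequality $t^{1/q}\le m^{-2/n}t^{1/r}$ holds only if $t=0$ or $t\ge m$. By \eqref{Gbounds} it holds for $t=\|U\|_q^q$, so $\|U\|_q^q\ge m$. By the Brezis--Lieb lemma \cite{BL83},
$$\lim_{i\to\infty}\|U_i-U\|_q^q=\lim_{i\to\infty}\|h_i\|_r^r=\bar m-\|U\|_q^q<m.$$
By \eqref{remainder} and \eqref{Gbounds}, this common limit satisfies the same inequality, so it is zero. A further symmetry sends $-U$ to $V$.
\end{proof}

\begin{cor}\label{minimizing}
Let $u_i\in\cE$ satisfy $\|u_i\|_q^q=m$ and $E(u_i)\to m$. Then, after passing to a subsequence and applying symmetries, $u_i\to V$ in $L^q$. In particular, $E(V)=\|V\|_q^q=m$.
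\end{cor}

\begin{proof}
Choose $g_i\in\cG$ with $\|g_i-|u_i|^a\|_r\to0$, so that $\|g_i^k-|u_i|^{q-1}\|_{q'}\to0$, and let $\phi_i:=-Gg_i\in\cE$. By \eqref{Gbounds}, $\|\phi_i\|_q\le m^{1/q}+o(1)$. By \eqref{H1},
$$m+o(1)=\int|u_i|g_i^k\le E(u_i)^{\frac1{k+1}}E(\phi_i)^{\frac k{k+1}}.$$
Therefore $\int|\phi_i||u_i|^{q-1}=E(\phi_i)+o(1)\ge m-o(1)$. Testing $|\phi_i+u_i|$ against $|u_i|^{q-1}$, we get $\|\phi_i+u_i\|_q\ge2m^{1/q}-o(1)$. The uniform convexity of $L^q$ then yields $\|\phi_i-u_i\|_q\to0$. Thus Proposition~\ref{PS} applies to $\phi_i$, and the first claim follows.

Sequences as in the statement exist by the definition of $S$. So $\|V\|_q^q=m$, and $E(V)=m$ by \eqref{EL}.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{critical}}\label{sect:proof}

It remains to choose the point of $\cM$ around which to expand. We minimize $J(u,\cdot\,)$, which amounts to the selection principle used in \cite[Lemma 4.1]{FZ}.

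\begin{lem}\label{orthogonal}
For every $u\in\cE\setminus\{0\}$, the function $J(u,\cdot\,)$ attains its minimum on $\cM$ at some $v$ such that $u-v$ is orthogonal to $T_v\cM$. Moreover, $\delta(u)\le J(u,v)$.
\end{lem}

\begin{proof}
For $W\in\cM_1$ let $\tau(W):=\frac1m\int|u||W|^{q-1}>0$. By \eqref{exp},
\begin{equation}\label{Jt}
J(u,tW)=E(u)+m\bigl(kt^{k+1}-(k+1)t^k\tau(W)\bigr).
\end{equation}
The minimum over $t>0$ is attained at $t=\tau(W)$, and it equals $E(u)-m\tau(W)^{k+1}$. This is at least $\delta(u)$, because $\tau(W)\le m^{-1/q}\|u\|_q$.

When the parameters $(b,x_0)$ of $W$ leave every compact subset of $(0,\infty)\times\R^n$, we have $|W|^{q-1}\rightharpoonup0$ in $L^{q'}$. So $\tau$ attains its maximum at some $W$, and $v:=\tau(W)W$ minimizes $J(u,\cdot\,)$. The choice of $t$ gives $\int|W|^{q-1}(u-v)=0$. If $\xi$ is a derivative of $W$ with respect to $b$ or $x_0$, then $\int|W|^{q-2}\xi u=0$ by maximality, and $\int|W|^{q-2}\xi v=0$ because $\|W\|_q$ is constant on $\cM_1$. This proves the orthogonality.
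\end{proof}

We shall use two numerical inequalities. For $s,t\in\R$, with $C=C(q,\lambda)$,
\begin{align}
0\le|s+t|^q-|s|^q-q|s|^{q-2}st&\le\frac q2\Bigl(q-1+\frac\lambda2\Bigr)|s|^{q-2}t^2+C|t|^q,\label{num1}\\
|t|\,\bigl||s+t|^{q-1}-|s|^{q-1}\bigr|&\le\Bigl(q-1+\frac\lambda2\Bigr)|s|^{q-2}t^2+C|t|^q.\label{num2}
\end{align}
The upper bounds follow from Taylor's formula when $|t|/|s|$ is small, and otherwise the last term dominates.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $u\ne0$. The upper bound in \eqref{two sided} follows from Lemma~\ref{orthogonal} and $J\le kI$. Also, \eqref{norms} follows from the lower bound in \eqref{two sided}, from \eqref{diff}, and from
$$I(u,v)\ge I_0(u,v)\ge c\int|D^2v|^{k-1}|Du-Dv|^2\qquad\forall\,v\in\cM.$$

Suppose that the lower bound in \eqref{two sided} fails. By homogeneity, there are $u_i\in\cE$ with
\begin{equation}\label{contra}
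\|u_i\|_q^q=m,\qquad\delta(u_i)<\frac1i\inf_{v\in\cM}I(u_i,v).
\end{equation}
Letting $t\to0$ in \eqref{Jt}, we see that the infimum is at most $E(u_i)$. Since $\delta(u_i)=E(u_i)-m$, it follows that $E(u_i)\to m$. By Corollary~\ref{minimizing} we can assume that $u_i\to V$ in $L^q$, and then $J(u_i,V)\to0$ by \eqref{exp}.

Let $v_i$ be given by Lemma~\ref{orthogonal}. Then $J(u_i,v_i)\to0$, and $\|v_i\|_q^q\to m$ by \eqref{diff}. We apply a symmetry and multiply by a factor tending to $1$, so that $v_i=V$. This preserves the inequality in \eqref{contra}.

Write $w_i:=u_i-V$ and $J_i:=J(u_i,V)\to0$. Since $\int|V|^{q-1}w_i=0$, \eqref{exp} reads $E(u_i)=m+J_i$. On the other hand, by the concavity of $t\mapsto t^{(k+1)/q}$ and \eqref{num1},
$$S\|u_i\|_q^{k+1}\le m+\frac{k+1}q\Bigl(\int|u_i|^q-m\Bigr)\le m+\frac{k+1}2\Bigl(q-1+\frac\lambda2\Bigr)\int|V|^{q-2}w_i^2+C\|w_i\|_q^q.$$
For large $i$, Proposition~\ref{nonlinear gap} and \eqref{diff} now give
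$$\delta(u_i)\ge\Bigl(1-\frac{q-1+\lambda/2}{q-1+\lambda}\Bigr)J_i-CJ_i^{\frac q{k+1}}\ge cJ_i\ge c\,I(u_i,V),$$
where we used that $q>k+1$. This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{critical}]
Set $\mathcal R(u):=\|\sigma_k[u]-|u|^{q-1}\|_{q'}$. By \eqref{diff} and $I\le J$, it suffices to bound $\inf_{\cM_1}J(u,\cdot\,)$. Suppose that there are functions $u_i$ as in the statement with
\begin{equation}\label{contra2}
\inf_{v\in\cM_1}J(u_i,v)>i\,\mathcal R(u_i)^{\frac{k+1}k}.
\end{equation}
By H\"older's inequality,
\begin{equation}\label{test u}
\bigl|E(u_i)-\|u_i\|_q^q\bigr|\le C\,\mathcal R(u_i).
\end{equation}
Hence $J(u_i,V)\le E(u_i)+km\le C(1+\mathcal R(u_i))$, and \eqref{contra2} forces $\mathcal R(u_i)\to0$. By Proposition~\ref{PS} we can assume that $u_i\to V$ in $L^q$. Then $E(u_i)\to m$ and $J(u_i,V)\to0$. As in the previous proof, after a symmetry the function given by Lemma~\ref{orthogonal} is $v_i=t_iV$, with $t_i\to1$ and $J(u_i,v_i)\to0$.

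We take $i$ large and drop it from the notation. Let $w:=u-v$, $I:=I(u,v)$, $\mathcal R:=\mathcal R(u)$, and $Q:=\int|v|^{q-2}w^2$. Since $\int w\,\sigma_k[v]=\int w|v|^{q-1}=0$, it follows from \eqref{defI} and \eqref{num2} that
$$I=-\int w\bigl(\sigma_k[u]-|v|^{q-1}\bigr)\le\mathcal R\|w\|_q+\Bigl(q-1+\frac\lambda2\Bigr)Q+C\|w\|_q^q.$$
Proposition~\ref{nonlinear gap}, applied to $u/t$, gives $I\ge t^{k+1-q}(q-1+\lambda)Q$. Using also \eqref{diff}, we can absorb the last two terms. We obtain $I\le C\mathcal RI^{1/(k+1)}$, that is, $I\le C\mathcal R^{(k+1)/k}$.

It remains to estimate $t$. By \eqref{exp} and \eqref{num1}, we have $E(u)=t^{k+1}m+O(I)$ and $\|u\|_q^q=t^qm+O(I)$. So \eqref{test u} yields $|t-1|\le C(\mathcal R+I)\le C\mathcal R$. Finally, \eqref{Jt} with $\tau(V)=t$ gives
$$J(u,V)=J(u,v)+m\bigl(t^{k+1}-(k+1)t+k\bigr)\le kI+C\mathcal R^2\le C\mathcal R^{\frac{k+1}k},$$
which contradicts \eqref{contra2}.
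\end{proof}

\appendix

\section{The inverse of the Hessian operator}\label{app:G}

We define $G$ by approximation from smooth data, in the spirit of Trudinger's weak solutions \cite{T}. We rely on three published results.

\smallskip
\noindent(a) {\it Caffarelli--Nirenberg--Spruck} \cite{CNS}. If $g$ is smooth and positive on a closed ball, then $F[u]=g$ has an admissible solution that is smooth up to the boundary and vanishes there.

\smallskip
\noindent(b) {\it Evans--Krylov--Caffarelli} \cite[Theorems 6.6 and 8.1]{CC}. Viscosity solutions of $\tilde F(D^2u)=g$ are of class $C^2$ if $\tilde F$ is concave and uniformly elliptic and $g$ is locally H\"older continuous.

\smallskip
\noindent(c) {\it Labutin} \cite{La}, see also \cite{PV}. For $u\in\cK$,
\begin{equation}\label{wolff}
|u(x)|\le C(n,k)\int_0^\infty\Bigl(t^{2k-n}\int_{B(x,t)}\sigma_k[u]\Bigr)^{\frac1k}\,\frac{dt}t.
\end{equation}
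(The local estimate in \cite{La} has an additional term $C\inf_{B(x,R)}|u|$, which disappears as $R\to\infty$.)

\smallskip
We also use the comparison principle: if $u_1,u_2$ are admissible in a bounded open set $\Omega$, continuous on $\overline\Omega$, and $F[u_1]\ge F[u_2]$, then $u_1-u_2\le\max_{\partial\Omega}(u_1-u_2)$. Indeed, by the superadditivity of $F$, the function $u_1+\ez|x|^2-u_2$ has no interior maximum.

\begin{lem}\label{regularity}
Let $u_j$ be admissible in $B_j$. Assume that $u_j\to u$ and $F[u_j]\to g>0$ locally uniformly in $\R^n$, and that
$$u(x+h)+u(x-h)-2u(x)\le C|h|^2\qquad\forall\,x\in\R^n,\ |h|\le1.$$
Then $D^2u\in L^\infty$. If in addition $g$ is locally Lipschitz, then $u$ is $C^2$ and admissible, and $F[u]=g$.
\end{lem}

\begin{proof}
In the sense of distributions $D^2u\le C\,{\rm Id}$ and $\Delta u\ge0$, so $D^2u\in L^\infty$.

At almost every point $x_0$, the function $u$ has a second order expansion with Hessian $M=D^2u(x_0)$. For $\ez>0$, paraboloids with Hessian $M+\ez\,{\rm Id}$ touch $u_j$ from above at points converging to $x_0$. This gives $M\in\overline\Gamma_k$ and $F(M)\ge g(x_0)>0$, so $M\in\Gamma_k$. Touching from below with Hessian $M-\ez\,{\rm Id}\in\Gamma_k$ gives $F(M)\le g(x_0)$.

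Hence, on any fixed ball, $D^2u$ takes values almost everywhere in a compact set $K\subset\Gamma_k$. The operator $\tilde F(M):=\min_{M'\in K}\tr(DF(M')M)$ is concave, uniformly elliptic, and equal to $F$ on $K$. So $u$ is a $W^{2,\infty}$ solution, and thus a viscosity solution, of $\tilde F(D^2u)=g$. We conclude by (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{G}]
$\bullet$ {\it Step 1: existence for $g\in\cG$.} Recall that $F[V]=|V|^a$, and let $g+|D^2g|\le KF[V]$. Let $u_j$ be the solution in $B_j$ given by (a), and let $\ez_j$ be the value of $K|V|$ on $\partial B_{j-1}$. By comparison, $KV\le u_j\le0$, and $|u_j-u_l|\le\ez_j$ in $B_j$ for $l>j$. So $u_j$ converges locally uniformly to a function $u$ with $KV\le u\le0$.

There is a constant $K'$ such that $\frac12(g(\cdot+h)+g(\cdot-h))\ge g-K'|h|^2F[V]$ for $|h|\le1$. By superadditivity, the nonpositive function
$$\tilde u_j:=\tfrac12\bigl(u_j(\cdot+h)+u_j(\cdot-h)\bigr)+K'|h|^2V$$
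satisfies $F[\tilde u_j]\ge g$ in $B_{j-1}$. Hence $\tilde u_j-u_j\le\ez_j$ there. Letting $j\to\infty$, we see that Lemma~\ref{regularity} applies. Thus $u\in\cK$, $F[u]=g$, and $E(u)\le K^{k+1}E(V)$. This solution is unique in $\cK$ by comparison, and we set $Gg:=-u$.

\smallskip
\noindent$\bullet$ {\it Step 2: a priori bounds.} We follow Hedberg's argument \cite{H}. Let $u\in\cK$ and $g:=F[u]$, and let $g^\sharp$ be the $k$-th root of the Hardy--Littlewood maximal function of $g^k$. For $s$ and $p$ as in (iv), set
$$N_s:=\sup_{x,t}\,t^{n/s}\Bigl(t^{-n}\int_{B(x,t)}g^k\Bigr)^{1/k}\le C\|g\|_s.$$
Splitting the integral in \eqref{wolff} at $t_0$ gives $|u|\le C\bigl(t_0^2g^\sharp+t_0^{2-n/s}N_s\bigr)$. Optimizing in $t_0$, we get $|u|\le C(g^\sharp)^{s/p}N_s^{1-s/p}$. Since $s>k$, the maximal theorem yields
$$\|u\|_p\le C\|g\|_s^{s/p}N_s^{1-s/p}\le C\|g\|_s.$$
The case $s=r$ is (v). Splitting at $t_0=1$ and using H\"older's inequality, we also find $\|u\|_\infty\le C(\|g\|_n+\|g\|_r)$.

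\smallskip
\noindent$\bullet$ {\it Step 3: comparison and extension.} Let $u_1,u_2,H$ be as in (iii), allowing also $H=\R^n$, and let $f:=(F[u_1]-F[u_2])_+\mathbf 1_H$. Choose $\psi_j\in\cG$ such that $\psi_j\ge f$ in $H\cap B_j$ and $\psi_j\to f$ in $L^r$. Then $F[u_2-G\psi_j]\ge F[u_2]+\psi_j\ge F[u_1]$ in $H\cap B_j$, so
\begin{equation}\label{compare}
u_2-u_1\le G\psi_j+\max_{\partial B_j}|u_1|\qquad\text{in }H\cap B_j.
\end{equation}
Take $H=\R^n$. By Step 2 and Fatou's lemma, $\|(u_2-u_1)_+\|_q\le C\|f\|_r$, and hence
$$\|u_1-u_2\|_q\le C\,\|F[u_1]-F[u_2]\|_r.$$
This shows that $G$ extends from $\cG$ to a Lipschitz map $L^r_+\to L^q_+$, and that the extension satisfies (i).

We can now let $j\to\infty$ in \eqref{compare}. This proves (iii), and also the inequality in (ii) for $g_1,g_2\in\cG$. The invariances in (ii) hold on $\cG$ by uniqueness, and all of (ii) extends to $L^r_+$ by continuity. Finally, (iv) follows from Step 2 and Fatou's lemma, by approximating $g$ with elements of $\cG$ in all the norms involved.
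\end{proof}

\section{Classification of the solutions}\label{app:class}

\begin{proof}[Proof of Proposition~\ref{classification}]
Set $u:=-U$ and $g:=U^a$, and note that $U^{a-1}\in L^{n/2}$. In this proof the constants may depend on $U$.

\smallskip
\noindent$\bullet$ {\it Step 1: $U$ is continuous, positive, and tends to zero at infinity.} We argue in the manner of Brezis and Kato \cite{BK}. Let $\Omega:=B_R\cap\{U\le R\}$, and define
$$\Phi f:=G\bigl(\mathbf 1_{\R^n\setminus\Omega}\,U^{a-1}f\bigr)\qquad\text{for }f\in L^q_+.$$
Note that $an>q$. By Proposition~\ref{G}(iv) and H\"older's inequality, for large $R$ we have $\|\Phi f\|_p\le\frac12\|f\|_p$ both for $p=q$ and for $p=an$. The function $U_0:=G(g\mathbf 1_\Omega)$ belongs to $L^q\cap L^{an}$, and $U\le U_0+\Phi U$. Since $\Phi$ is monotone and subadditive,
$$U\le\sum_{j<l}\Phi^jU_0+\Phi^lU\qquad\forall\,l\ge1.$$
The last term tends to zero in $L^q$. So $U\in L^{an}$, that is, $g\in L^r\cap L^n$.

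By Proposition~\ref{G}(ii) and (iv), $U=Gg$ is then a uniform limit of functions $Gg_j$ with $g_j\in\cG$. Hence $U$ and $g$ are continuous and tend to zero at infinity. We may therefore choose $g_j\to g$ both in $L^r$ and uniformly, and then $u_j:=-Gg_j\to u$ uniformly. In particular $u$ is subharmonic, so $U>0$.

\smallskip
\noindent$\bullet$ {\it Step 2: $u$ belongs to $\cK$ and solves \eqref{EL}.} Fix $|h|\le1$ and write $\bar f:=\frac12(f(\cdot+h)+f(\cdot-h))$. Let $\Theta:=(U-\bar U)_+\in L^q\cap L^\infty$. By subadditivity, $G\bar g\le\bar U$. By the convexity of $t\mapsto t^a$, we have $\bar g\ge\bar U^a\ge g-aU^{a-1}\Theta$. Hence
$$\Theta\le(Gg-G\bar g)_+\le a\,G(U^{a-1}\Theta),$$
and Proposition~\ref{G}(iv) gives
$$\|\Theta\|_q+\|\Theta\|_\infty\le C\bigl(\|U^{a-1}\Theta\|_r+\|U^{a-1}\Theta\|_n\bigr).$$
Since $U^{a-1}\in L^{n/2}\cap L^n$, we can fix $R$, independent of $h$, so large that the contribution of $\R^n\setminus B_R$ is absorbed by the left-hand side. Then
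$$\|\Theta\|_\infty\le C\|\Theta\|_{L^n(B_R)}\le C\|\Theta\|_{L^1(B_R)}^{1/n}\|\Theta\|_\infty^{1-1/n}.$$
Now $|D^2u_j|\le\Delta u_j$, and the $u_j$ are uniformly bounded subharmonic functions. Therefore
$$\|\Theta\|_\infty\le C\|\Theta\|_{L^1(B_R)}\le C|h|^2\sup_j\int_{B_{R+1}}\Delta u_j\le C|h|^2.$$
By Lemma~\ref{regularity}, $D^2u$ is bounded. So $g$ is locally Lipschitz, and the same lemma proves the claim.

\smallskip
\noindent$\bullet$ {\it Step 3: $U$ is radial.} We use moving planes in the integral form of Chen, Li, and Ou \cite{CLO}. Fix a unit vector $e$ and let $H_t:=\{x\cdot e>t\}$. Let $U_t$ be the reflection of $U$ across $\partial H_t$, and set $\Sigma_t:=H_t\cap\{U>U_t\}$. By Proposition~\ref{G}(iii),
$$\|U-U_t\|_{L^q(\Sigma_t)}\le C\|U^{a-1}(U-U_t)\|_{L^r(\Sigma_t)}\le C\|U\|_{L^q(\Sigma_t)}^{a-1}\|U-U_t\|_{L^q(\Sigma_t)}.$$
So $\Sigma_t$ is empty as soon as $\int_{\Sigma_t}U^q$ is small enough, and in particular for large $t$.

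Let $t_0$ be the infimum of those $t$ such that $\Sigma_{t'}=\emptyset$ for all $t'\ge t$. It is finite by Step 1. The function $Z:=U_{t_0}-U$ is nonnegative in $H_{t_0}$, where it satisfies
$$\tr(\bar T D^2Z)=U^{q-1}-U_{t_0}^{q-1}\le0,\qquad\bar T:=\int_0^1D\sigma_k\bigl(-sD^2U-(1-s)D^2U_{t_0}\bigr)\,ds.$$
The matrix $\bar T$ is continuous and positive definite. By the strong maximum principle, either $Z\equiv0$ or $Z>0$ in $H_{t_0}$. In the second case $\mathbf 1_{\Sigma_t}\to0$ almost everywhere as $t\to t_0$. Then $\Sigma_t=\emptyset$ for all $t$ near $t_0$, against the definition of $t_0$.

Thus $U$ has a hyperplane of symmetry orthogonal to every direction. After a translation, $U$ is symmetric with respect to the coordinate hyperplanes, hence even. Every hyperplane of symmetry then contains the origin, since otherwise $U$ would be periodic. So $U$ is radial.

\smallskip
\noindent$\bullet$ {\it Step 4: conclusion.} For radial functions, $\sigma_k[u]=\frac1k\binom{n-1}{k-1}\rho^{1-n}\bigl(\rho^{n-k}(u')^k\bigr)'$. Also $u'\ge0$, because $u$ is subharmonic. So \eqref{EL} gives
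$$u'(\rho)=c(n,k)\,\rho\,\Bigl(\int_0^1s^{n-1}|u(s\rho)|^{q-1}\,ds\Bigr)^{1/k}.$$
Let $W\in\cM_1$ be the dilate of $V$ with $W(0)=u(0)$. It satisfies the same identity. Hence $|u'-W'|(\rho)\le C(R)\max_{[0,\rho]}|u-W|$ for $\rho\le R$, and Gronwall's lemma yields $u=W$.
\end{proof}

\end{document}
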